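# Categorical monodromy for all toric Calabi–Yau quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental group of the complement of the GKZ discriminant acts on the derived category of a toric Calabi–Yau GIT quotient, in every dimension and rank. Toric loops act by line bundles, and wall-crossing paths act by window equivalences. We also prove the conjecture of Aspinwall–Plesser–Wang that the monodromy around each component of the discriminant is the twist of a spherical functor from the associated Higgs quotient. As an application, we obtain monodromy actions for compact Calabi–Yau complete intersections in toric varieties.

## 1. Introduction

### 1.1 Setting

Let a torus $T$ act faithfully on $V=\mathbb C^n$ through $SL(V)$, with diagonal coordinates $y_i$. As in Kite–Segal [KS], there are dual exact sequences
$$0\to L\to\mathbb Z^n\xrightarrow{A}N\to0,\qquad 0\to M\to\mathbb Z^n\to L^\vee\to0,$$
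and we assume that the vectors $a_i=A(e_i)$ are distinct. We also write $A$ for the set of these vectors, and identify its subsets with sets of indices.

The vector $\mathbf 1=(1,\dots,1)$ lies in $M$, and $h=\langle\mathbf 1,-\rangle$ satisfies $h(a_i)=1$. Put
$$\Pi=\operatorname{conv}A,\qquad C=\mathbb R_{\ge0}\Pi,\qquad \mathbb T=(\mathbb C^*)^n/T,\qquad R=\mathcal O(V)^T.$$
A *face* of $A$ is its intersection with a face of $\Pi$. For $I\subset A$, let $N_I$ be the lattice generated by $I$.

A vector $\omega\in\mathbb R^n$ gives a stability condition and a subdivision of $A$. Its *cells* are the sets $\{i:\ell(a_i)=\omega_i\}$, for linear $\ell$ with $\ell(a_i)\le\omega_i$ for all $i$. For $\omega$ in a chamber this is a triangulation $\Sigma$, and the GIT quotient is a smooth Deligne–Mumford stack $X_\Sigma$, called a *phase*. Each $m\in\mathbb Z^n$ gives an equivariant line bundle $\mathcal O(m)=\mathcal O(\sum m_i\{y_i=0\})$.

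Let a wall with primitive normal $b\in L\subset\mathbb Z^n$ separate phases $X_\pm$, with $\langle\omega,b\rangle>0$ on the side of $X_+$. Put $\eta=\sum_{b_i>0}b_i$. For $\theta\in\mathbb R^n$ with $\langle\theta,b\rangle\notin\eta/2+\mathbb Z$, the *window* is
$$\mathsf W_\theta=\{m\in\mathbb Z^n:|\langle m+\theta,b\rangle|<\eta/2\}.$$
Let $V_0$ be the semistable locus on the wall. The subcategory of $D^b([V_0/T])$ generated by the $\mathcal O(m)$, $m\in\mathsf W_\theta$, restricts by equivalences to both $D^b(X_\pm)$. The same holds $\mathbb T$-equivariantly [HHP, Se, HL, BFK]. This defines the *window equivalence* $\Phi_\theta:D^b(X_+)\to D^b(X_-)$.

Finally, let $E_A$ be the principal $A$-determinant [GKZ] and $\mathcal U=\mathbb C^n\setminus\{E_A=0\}$. The *FI parameter space* is $(\mathcal U\cap(\mathbb C^*)^n)/M_{\mathbb C^*}$. It is open in the stack $[\mathcal U/M_{\mathbb C^*}]$.

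### 1.2 Results

**Theorem A.** *There is a local system $\mathcal D$ of dg categories on $\mathcal U$, linear over $R$ and $\mathbb T$-equivariant, with the following properties.*

1. *Let $c=\exp(-\omega+2\pi i\theta)$, with $\omega$ in the chamber of $\Sigma$ and sufficiently far from its boundary. There are equivalences $\mathcal D_c\simeq D^b(X_\Sigma)$, parallel in $(\omega,\theta)$. The loop from $\theta$ to $\theta+m$ acts by $\otimes\,\mathcal O(m)$.*
2. *Let $\omega_0$ lie in the relative interior of a wall, let $\langle\omega',b\rangle>0$, and let $\langle\theta,b\rangle\notin\eta/2+\mathbb Z$. For $s\gg t_0\gg0$, the path $\exp(-s\omega_0-t\omega'+2\pi i\theta)$, with $t$ running from $t_0$ to $-t_0$, lies in $\mathcal U$. Transport along it is $\Phi_\theta$.*

Pulling back along a splitting of $\mathbb Z^n\to L^\vee$ gives the local system on the FI parameter space predicted in [KS, §1.2]. In particular, every relation in its fundamental groupoid between wall-crossing paths and toric loops holds between the corresponding functors.

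The loops $m\in M$ act trivially on $D^b(X_\Sigma)$. So we also obtain a homomorphism
$$\pi_1[\mathcal U/M_{\mathbb C^*}]\to\operatorname{Auteq}D^b(X_\Sigma).$$
This proves the *toric HMS monodromy conjecture* [BHH, Conjecture 1.2].

The components of $\{E_A=0\}$ that meet $(\mathbb C^*)^n$ are the discriminants $\nabla_\Gamma$ of certain faces $\Gamma$. The *Higgs problem* of $\Gamma$ is the action on $\mathbb C^{A\setminus\Gamma}$ of the torus with cocharacter lattice $\ker(\mathbb Z^{A\setminus\Gamma}\to N/N_\Gamma)$. Let $Z_\Gamma$ be a minimal phase of this problem, meaning that the closure of its chamber contains $(-1,\dots,-1)$. These are the stacks of [KS, §3.3]. For $\Gamma=A$ we get a point.

**Theorem B.** *For every phase $X$ and every such component $\nabla_\Gamma$, the monodromy along any positively oriented meridian of $\nabla_\Gamma$ is the twist of a spherical functor $D^b(Z_\Gamma)\to D^b(X)$.*

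This is the conjecture of [APW], as stated in [KS, §1.4].

**Corollary C.** *Let $P$ be a smooth projective toric variety, or a projective toric orbifold with torsion-free Picard group. Let $L_1,\dots,L_k$ be nef line bundles with product $K_P^{-1}$, and let $Y\subset P$ be the zero locus of a regular section of $\bigoplus L_j$. Then the fundamental group of the FI parameter space of $\operatorname{Tot}(\bigoplus L_j^{-1})$ acts on $D^b(Y)$. The large radius loops act by line bundles restricted from $P$.*

Such an action was predicted by Kontsevich; see the introduction of [HK].

### 1.3 Previous results

The numerical conjecture of Kite–Segal was proved by Huang–Zhou [HZ], building on Horja–Katzarkov [HK]. The monodromy action that motivated it was known in the following cases:

- rank one, where there are no relations to check;
- $A_n$ surface singularities and their deformations [ST, DS];
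- some further examples due to Kite (see [KS]);
- quasi-symmetric representations [HLSam], whose discriminant is a hyperplane arrangement in logarithmic coordinates.

Barbieri–Hanlon–Hicks [BHH] record the last class as the largest known and the general case as open. Špenko–Van den Bergh [ŠV] constructed an action on the derived category of the toric boundary $\partial X$, and on $K_0(X)$ when $X$ is a scheme, but not on $D^b(X)$.

We do not claim that the action is faithful. Nor do we match the individual meridians near a wall with the individual factors of a chosen semi-orthogonal decomposition.

### 1.4 Method

The algebraic moment map turns the mirror potential into a Lipschitz function $W$ on part of the cotangent bundle of a real torus. Our category consists of the sheaves microsupported in $W^{-1}(\mathbb R_{\ge0})$. One Poisson bracket inequality shows that this category is locally constant off the discriminant. The inequality survives toric degeneration, so we can compute on the toric boundary of the parameter space. No presentation of the fundamental group is needed.

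We borrow several ideas. Adjoints are computed by wrapping in [Kuo], and limits of sheaves under contracting flows appear in [NS]. The interleaving arguments come from Tamarkin's theory [GS, AI, GV]. Shifted toric skeleta are related to windows in [HZ2].

## 2. Potentials

In §§2–4 we use only that the $a_i\in N$ have height one and span $N_{\mathbb R}$. The results therefore also apply to every maximal cell of a subdivision.

Fix a Euclidean norm with $|a_i|\le1$. Write $e(s)=\exp(2\pi is)$, $\mathbb S=M_{\mathbb R}/M$, and $x_i=\langle x,a_i\rangle$ for $x\in M_{\mathbb R}$.

### 2.1 The moment map and its limits

For $\rho\in\mathbb R^n_{>0}$ and $p\in C$, let $\xi^\rho(p)$ minimize the strictly convex function $\sum\xi_i\log(\xi_i/\rho_i)$ on the polytope $\{\xi\ge0:A\xi=p\}$. This is the inverse of the algebraic moment map [Fu, §4.2]. It is continuous and homogeneous of degree one. Its values on the interior of $C$ are exactly the vectors $(\rho_i\exp\langle y,a_i\rangle)_i$ with $y\in M_{\mathbb R}$, and the analogous statement holds on each face.

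Differentiating on the interior gives
$$\partial_q\xi_i=\xi_i\,a_i^{\top}\mathsf G^{-1}q,\qquad \mathsf G=\sum_j\xi_ja_ja_j^{\top}.\tag{1}$$

**Lemma 1.** *The maps $\xi^\rho$ have a common Lipschitz constant $K$.*

*Proof.* This is the classical bound for weighted least squares. Expression (1) is the derivative at $t=0$ of $\log\det(\mathsf G+t\xi_iqa_i^\top)$. By Cauchy–Binet,
$$\partial_q\xi=\frac{\sum_I\det(A_I)^2\big(\prod_{i\in I}\xi_i\big)A_I^{-1}q}{\sum_I\det(A_I)^2\prod_{i\in I}\xi_i},$$
where $I$ runs over the bases of $N_{\mathbb R}$ contained in $A$. This is a convex combination of finitely many fixed linear maps. ∎

Let $\Xi$ be the closure of the set of all $\xi^\rho$ under uniform convergence on $\Pi$. By Lemma 1, pointwise convergence suffices.

Suppose we add to the minimized function a nonnegative linear penalty that vanishes on a face of the polytope and tends to infinity off it. Then the minimizers converge to the minimizer on that face. This gives the first two of the following limits.

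**(L1)** As $s\to\infty$, $\xi^{\rho e^{-s\omega}}$ converges to a map $\xi^{\rho,\omega}$, locally uniformly in $\rho$. On the cone over a cell $I$ of $\omega$, the limit is the map $\xi^\rho$ of the configuration $I$. For a triangulation $\Sigma$ it is the piecewise linear section $\xi^\Sigma$. Likewise $\xi^{\rho e^{-t\omega'},\omega}\to\xi^{\rho,\omega+\epsilon\omega'}$ as $t\to\infty$, for small $\epsilon>0$.

**(L2)** The map $\rho\mapsto\xi^\rho$ extends continuously to those $\rho\ge0$ that are positive at the vertices of $\Pi$. Here $\xi_i^\rho=0$ if $\rho_i=0$.

**(L3)** If the ball of radius $r$ about $\omega$ lies in the chamber of $\Sigma$, then $\xi=\xi^{e^{-\omega}}$ is within $O(1/r)$ of $\xi^\Sigma$ on $\Pi$. Indeed $r|\xi-\xi^\Sigma|\le\langle\omega,\xi-\xi^\Sigma\rangle$, and the right side is bounded by the oscillation of $\sum\xi_i\log\xi_i$ on the unit simplex.

### 2.2 Nondegenerate potentials

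A *potential* is a map $z:\mathbb S\times C\to\mathbb C^n$ of the form
$$z_i(x,p)=\xi_i(p)\,e(x_i-\theta_i),\qquad \xi\in\Xi,\ \theta\in\mathbb R^n.$$
We write $z=(\xi,\theta)$ and use the topology of uniform convergence on $\mathbb S\times\Pi$. Define
$$W=\sum z_i,\qquad w=u+iv=W/h,\qquad g=|Az-wp|^2/h^2.$$
The functions $w$ and $g$ have degree zero, so we regard them as functions on $\mathbb S\times\Pi$. We have $|w|\le1$ and
$$w(x+s\mathbf 1,p)=e(s)\,w(x,p).\tag{2}$$

Call $z$ *nondegenerate* if $Az$ has no zero on $\mathbb S\times\Pi$. Since $W=h(Az)$, this is equivalent to
$$\mu(z):=\min(u^2+v^2+g)>0.$$
Let $\mathcal N$ be the open set of nondegenerate potentials.

Let $c_i=\rho_ie(\theta_i)$ be nonzero at the vertices, and put $z^c=(\xi^\rho,\theta)$. By (L2) this depends continuously on $c$. Over the relative interior of the cone on a face $\Gamma$, the values of $z^c$ are the vectors $(\bar c_iy^{a_i})_{i\in\Gamma}$ with $y\in M_{\mathbb C^*}$. Thus $z^c$ is degenerate exactly when some face polynomial $\sum_{i\in\Gamma}c_iy^{a_i}$ has a critical point on the torus. This is the condition $E_A(c)=0$ ([GKZ, Ch. 10]; see also [ŠV, §3.1]). We obtain a continuous map
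$$\mathcal U\to\mathcal N,\qquad c\mapsto z^c.$$

Similarly, for $c\in(\mathbb C^*)^n$, the limit $z^{c,\omega}=(\xi^{\rho,\omega},\theta)$ is nondegenerate exactly when $E_I(c)\ne0$ for all maximal cells $I$. In particular every $(\xi^\Sigma,\theta)$ is nondegenerate.

### 2.3 The flow inequality

We regard $\mathbb S\times C$ as a subset of $T^*\mathbb S$. Hamilton's equations are $\dot x=\partial_pH$ and $\dot p=-\partial_xH$.

**Lemma 2.** *Let $z$ be any potential and $0<\epsilon<1$. There is a smooth function $\tilde W$ on $T^*\mathbb S\setminus0$, homogeneous of degree one, such that the flow of $H=-\operatorname{Im}\tilde W/2\pi$ preserves $\mathbb S\times(C\setminus0)$. On this set, writing $\tilde W/h=\tilde u+i\tilde v$, we have*
$$|\tilde u-u|,\ |\tilde v-v|\le\epsilon,\qquad \frac{d\tilde v}{dt}=-\tilde u\tilde v,\qquad \frac{d\tilde u}{dt}\ge v^2+g-\epsilon.\tag{3}$$

*Proof.* By uniform approximation we may assume $\xi=\xi^\rho$. Put $\phi_i=2\pi(x_i-\theta_i)$. For smooth $\tilde\xi_i(p)$ of degree one and $\tilde W=\sum\tilde\xi_i\,e(x_i-\theta_i)$, Hamilton's equations give
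$$\dot p=\sum_j\tilde\xi_j\cos\phi_j\,a_j,\qquad \dot h=\operatorname{Re}\tilde W,\qquad \frac d{dt}\operatorname{Re}\tilde W=\sum_{i,j}\tilde\beta_{ij}\cos(\phi_i-\phi_j),\tag{4}$$
where $\tilde\beta_{ij}=\tilde\xi_j\,\partial_{a_j}\tilde\xi_i$. Also $\operatorname{Im}\tilde W$ is conserved, which gives the equation for $\tilde v$.

For $\xi$ itself, on the interior of $C$, (1) gives the symmetric matrix $\beta_{ij}=\xi_i\xi_j\,a_i^\top\mathsf G^{-1}a_j$. We have $\mathsf G\mathbf 1=p$ and $\mathsf G\le h\cdot\mathrm{Id}$. So $p$ is orthogonal to $Az-wp$ in the metric $\mathsf G^{-1}$, and
$$\sum\beta_{ij}\cos(\phi_i-\phi_j)=|Az|^2_{\mathsf G^{-1}}=h|w|^2+|Az-wp|^2_{\mathsf G^{-1}}\ge h(u^2+v^2+g).\tag{5}$$

It remains to smooth $\xi$ along $\partial C$. For small $\nu>0$, choose a smooth $\chi$ with $0\le\chi'\le1$, with $\chi=0$ on $(-\infty,\nu]$, and with $\chi'=1$ on $[2\nu,\infty)$. Fix $p_*$ in the relative interior of $\Pi$, and set
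$$p'=p+\frac{\nu}{K+1}h(p)p_*,\qquad \tilde\xi_i(p)=h(p')\,\chi\big(\xi_i(p')/h(p')\big).$$
This is smooth near $C\setminus0$. Extend it using a homogeneous cutoff. By Lemma 1, $\tilde\xi_i$ vanishes on every face of $C$ not containing $a_i$. So $\dot p$ is tangent to every face, and the flow preserves $C$.

On $\Pi$ we have $\tilde\xi_i(p)=\xi_i(p')+O(\nu)$ and $\partial\tilde\xi_i(p)=\chi'\cdot\partial\xi_i(p')+O(\nu)$. Wherever $\chi'\neq1$, symmetry gives $|\beta_{ij}|=|\beta_{ji}|\le K\xi_i=O(\nu)$. Hence $\tilde\beta_{ij}(p)=\beta_{ij}(p')+O(\nu)$. Now (4) and (5) give
$$\frac{d\tilde u}{dt}\ge u^2+v^2+g-\tilde u^2-O(\nu)=v^2+g-O(\nu).$$
Take $\nu$ small enough. ∎

## 3. Tools from sheaf theory

We use unbounded derived $\infty$-categories of sheaves of complex vector spaces, and $\operatorname{Hom}$ means the full complex. For the microlocal estimates of [KaS] in this setting, see [RS, Kuo].

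For a sheaf $F$ on $M_{\mathbb R}$, let $\operatorname{ss}(F)$ be the closure of the image of $SS(F)\setminus0$ in the cosphere bundle of $\mathbb S$. Let $\mathsf D$ be the category of sheaves with $SS(F)\subset M_{\mathbb R}\times C$. For $F\in\mathsf D$, the set $\operatorname{ss}(F)$ is compact in $\mathbb S\times\Pi$. We use three standard facts.

**(S1)** Sheaves microsupported in a given closed conic set are closed under limits and colimits. Their inclusion into all sheaves has a left adjoint [GV, Kuo].

**(S2)** Let $C'$ be a closed convex cone of covectors on a vector space. Sheaves with codirections in $C'$ are the sheaves for the coarser topology of open sets $U$ satisfying $U-C'^\vee\subset U$ [KaS, Proposition 5.2.3].

Thus the translations $S_q$ come with natural maps $\tau_q:F\to S_qF$ for $q\in C'^\vee$, which compose coherently. Explicitly, pull $F$ back by $(x,t)\mapsto x-tq$ and push forward along $t\in[0,1]$. Restriction to $t=0$ is an isomorphism, and restriction to $t=1$ gives $\tau_q$ [GS].

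On $\mathsf D$ we abbreviate $S_{s\mathbf 1}$ to $S_s$. Taking stalks in the coarser topology gives
$$F=\operatorname{colim}_{s\downarrow0}S_{-s}F.\tag{6}$$

**(S3)** Let $H$ be a smooth Hamiltonian of degree one on $T^*\mathbb S\setminus0$, with flow $\varphi_t$ lifted to $M_{\mathbb R}$. By [GKS], every $F$ extends to a sheaf $\mathcal F$ on $M_{\mathbb R}\times\mathbb R$ with
$$SS(\mathcal F)\setminus0=\{(\varphi_t(\zeta);\,t,-H(\zeta)):\zeta\in SS(F)\setminus0\}.$$
Its slices $F^t$ satisfy $F^0=F$ and $\operatorname{ss}(F^t)=\varphi_t\operatorname{ss}(F)$.

**Lemma 3.** *Let $F\in\mathsf D$, and suppose the flow preserves $\mathbb S\times(C\setminus0)$.*

*(a) If $H\ge0$ on $\operatorname{ss}(F)$, there is a map $F\to F^1$, equal to $\tau_s$ when $H=sh$. If $\varphi_t\operatorname{ss}(F)$ is disjoint from $\operatorname{ss}(G)$ for $0\le t<1$, then $\operatorname{Hom}(F^1,G)\to\operatorname{Hom}(F,G)$ is an isomorphism.*

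*(b) If $|H|\le\epsilon h$ on $\varphi_t\operatorname{ss}(F)$ for $0\le t\le1$, then $\tau:S_{-2\epsilon}F\to S_{2\epsilon}F$ factors through $F^1$.*

*Proof.* (a) The time component of $SS(\mathcal F)$ is nonpositive. By (S2) we obtain $F\simeq\pi_*(\mathcal F_{[0,1]})\to F^1$, where $\pi$ forgets time.

The sheaf $G$ is a retract of $\bigoplus_{m\in M}S_mG$, which has the same $\operatorname{ss}$ and is pulled back from $\mathbb S$. By adjunction we may therefore work on the compact manifold $\mathbb S$.

Let $\mathcal H$ be the pushforward of $\mathcal Hom(\mathcal F,\pi^!G)$ to the time line. The disjointness hypothesis extends to some interval $(-\nu,1)$. There $\mathcal H$ is locally constant, by [KaS, Propositions 5.4.14 and 5.4.4]. The map in question is $\Gamma_{\{1\}}\mathcal H\to\Gamma_{[0,1]}\mathcal H$. Its cone is the fibre of $\mathcal H((-\nu,1))\to\mathcal H((-\nu,0))$, which is zero.

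(b) Pull $\mathcal F$ back along a smooth map $\mathbb R\to[0,1]$ that fixes $0$ and $1$ and has derivative bounded by $2$ in absolute value. Both vectors $(2\epsilon\mathbf 1,\pm1)$ are nonnegative on the resulting microsupport. Restrict the identity $\tau_{(4\epsilon\mathbf 1,0)}=\tau_{(2\epsilon\mathbf 1,1)}\tau_{(2\epsilon\mathbf 1,-1)}$ to time zero. ∎

## 4. The local system

For a potential $z$, define
$$\mathcal C_z=\{F\in\mathsf D:\ W(SS(F))\subset\mathbb R_{\ge0}\}.$$
Let $L_z$ be the left adjoint to its inclusion.

**Lemma 4.** *Let $F\in\mathcal C_z$ have $\operatorname{ss}(F)\neq\varnothing$, and let $u_0$ be the minimum of $u$ on $\operatorname{ss}(F)$. Then some point of $\mathbb S\times\Pi$ has $w=u_0$ and $g=0$. In particular $u_0\ge\sqrt{\mu(z)}$.*

*Proof.* Suppose not. By compactness there is $\alpha>0$ such that $g\ge2\alpha$ wherever $|u-u_0|\le3\alpha$ and $|v|\le\alpha$. Apply Lemma 2 with $\epsilon\le\alpha/9$, and follow a trajectory from $\operatorname{ss}(F)$ for time one.

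Since $|\tilde u|\le2$, (3) gives $|\tilde v|\le8\epsilon$. Hence $|v|\le\alpha$ and $|H|\le2\epsilon h$ along the trajectory. The function $\tilde u$ starts at or above $u_0-\epsilon$, and has derivative at least $\alpha$ whenever $|\tilde u-u_0|\le2\alpha$. Thus $u\ge u_0+\alpha/2$ on $\operatorname{ss}(F^1)$.

Choose a strictly decreasing sequence $s_k\to0$. Since $\epsilon$ can be arbitrarily small, Lemma 3(b) factors each map $S_{-s_k}F\to S_{-s_{k+1}}F$ through such an $F^1$, translated by at most $s_k$. By (6), $F$ is the colimit of these translates. Now (S1) and (2) give $u\ge u_0+\alpha/2$ on $\operatorname{ss}(F)$, a contradiction. ∎

**Lemma 5 (wrapping).** *Let $z\in\mathcal N$ and $\Omega_z=\{u>0,\ v<0\}\subset\mathbb S\times\Pi$. Suppose $\operatorname{ss}(F)\subset\Omega_z$. Then*
$$\operatorname{Hom}(L_zF,G)\to\operatorname{Hom}(F,G)$$
*is an isomorphism for every sheaf $G$ on $M_{\mathbb R}$ with $\operatorname{ss}(G)\cap\Omega_z=\varnothing$.*

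*Proof.* Choose $0<\alpha\le1/4$ with $16\alpha^2\le\mu(z)$ and $u\ge\alpha$ on $\operatorname{ss}(F)$. We construct $F=F_0\to F_1\to\cdots$ with $\operatorname{ss}(F_k)\subset\{u\ge\alpha,\ v<0\}$.

Given $F_k$, choose $0<\epsilon_k\le2^{-k}\alpha^2$ such that $v\le-10\epsilon_k$ on $\operatorname{ss}(F_k)$. The Hamiltonian of Lemma 2 for $\epsilon_k$ is positive there. Let $F_k\to F_{k+1}=F_k^1$ be the map of Lemma 3(a).

Follow a trajectory from $\operatorname{ss}(F_k)$ for time one. Whenever $|\tilde u|\le2\alpha$, (3) gives
$$d\tilde u/dt\ge\mu(z)-u^2-\epsilon_k\ge6\alpha^2.$$
So $\tilde u\ge\alpha-\epsilon_k$ throughout, and $\tilde u\ge\alpha+\epsilon_k$ at the end. Also $\tilde v\le-9e^{-2}\epsilon_k<-\epsilon_k$ throughout. The trajectory therefore stays in $\Omega_z$ and ends with $u\ge\alpha$. This completes the induction. By Lemma 3(a), each $\operatorname{Hom}(F_{k+1},G)\to\operatorname{Hom}(F_k,G)$ is an isomorphism.

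Let $v_k$ be the maximum of $|v|$ on $\operatorname{ss}(F_k)$. Since $\tilde u\ge\alpha/2$, (3) gives
$$v_{k+1}\le e^{-\alpha/2}(v_k+\epsilon_k)+\epsilon_k.$$
Hence $v_k\to0$, and $F_\infty=\operatorname{colim}F_k$ lies in $\mathcal C_z$ by (S1). We have $\operatorname{Hom}(F_\infty,G)=\operatorname{Hom}(F,G)$ for all $G$ as in the statement. These include all objects of $\mathcal C_z$, so $F_\infty=L_zF$. ∎

Fix $0<\delta\le1/8$. Call $U\subset\mathcal N$ *small* if $\|w-w'\|_\infty<\sqrt{\mu(z)}\sin2\pi\delta$ for all $z,z'\in U$. Every point has a small neighbourhood. For $z,z'\in U$ and $F\in\mathcal C_z$, Lemma 4 gives
$$w'\ne0\quad\text{and}\quad|\arg w'|<2\pi\delta\quad\text{on }\operatorname{ss}(F).\tag{7}$$
Define the *transport functor*
$$P_{z,z'}=L_{z'}S_{-\delta}:\mathcal C_z\to\mathcal C_{z'}.$$

**Proposition 6.** *For $z,z',z''$ in a small set, $P_{z,z}\simeq\mathrm{id}$ and $P_{z',z''}P_{z,z'}\simeq P_{z,z''}$. Hence these functors are equivalences and define a representation of the fundamental groupoid of $\mathcal N$.*

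*Proof.* Let $F\in\mathcal C_z$ and $\delta\le s\le1/2$. By (2) and (7), $\operatorname{ss}(S_{-s}F)$ misses $\{w'\in\mathbb R_{\ge0}\}$. Lemma 3(a) shows that
$$L_{z'}S_{-s}F\to L_{z'}S_{-\delta}F\quad\text{is an isomorphism.}\tag{8}$$
In particular, transport does not depend on $\delta$. If $z'=z$, disjointness also holds for $0<s\le\delta$, so $L_zS_{-\delta}F\simeq F$.

Now let $G\in\mathcal C_{z''}$. By (7), $\operatorname{ss}(S_{-\delta}F)$ lies in $\Omega_{z'}$ and $\operatorname{ss}(S_\delta G)$ misses it. Lemma 5 gives
$$\operatorname{Hom}(S_{-\delta}L_{z'}S_{-\delta}F,G)=\operatorname{Hom}(L_{z'}S_{-\delta}F,S_\delta G)=\operatorname{Hom}(S_{-2\delta}F,G).$$
So the natural map $L_{z''}S_{-2\delta}F\to P_{z',z''}P_{z,z'}F$ is an isomorphism, and (8) finishes the composition law. Subdividing paths and homotopies gives the last claim. ∎

**Linearity.** Let $\mathcal R=\operatorname{QCoh}[\operatorname{Spec}R/\mathbb T]$, the derived category of $M$-graded $R$-modules. It is the category of presheaves on the ordered group $(M,\le)$, with convolution.

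By (S2), $\mathcal R$ acts on $\mathsf D$, with $R(m)$ acting by $S_m$. The action preserves each $\mathcal C_z$ and commutes with $S_s$ and $\tau_s$. Since $\mathcal R$ is generated by invertible objects, the adjoints $L_z$ are also $\mathcal R$-linear. So all of Proposition 6 is $\mathcal R$-linear. We define
$$\mathcal D_c=\text{the compact objects of }\ \mathcal C_{z^c}\otimes_{\mathcal R}\operatorname{QCoh}(\operatorname{Spec}R).$$
This base change takes coinvariants for $M$. On the coherent side it forgets $\mathbb T$-equivariance.

**Higher coherence.** Take $\delta=1/(16n)$ and triangulate $\mathcal U$ so that every closed simplex has small image in $\mathcal N$. Choose a potential $z_\sigma$ in each simplex $\sigma$. Put $\mathcal A_\sigma=S_{\delta\dim\sigma}\mathcal C_{z_\sigma}$, with localization functor $L_\sigma$.

For $\sigma<\sigma'<\sigma''$, (7) and Lemma 5 show that $L_{\sigma''}\to L_{\sigma''}L_{\sigma'}$ is an isomorphism on $\mathcal A_\sigma$. So the full subcategory $\{(F,\sigma):F\in\mathcal A_\sigma\}$ of $\mathsf D\times\{\text{face poset}\}$ is a cocartesian fibration [Lu, Proposition 2.4.2.8]. By (8), its transition functors are the transport equivalences. It therefore defines a homotopy coherent local system on $\mathcal U$, compatibly with the action of $\mathcal R$.

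The next lemma gives three ways to compute transport.

**Lemma 7.** *Let $z,z'$ lie in a small set and let $F\in\mathcal C_z$.*

*(a) Let $F'\in\mathcal C_{z'}$. Suppose there are maps $S_{-\delta}F\to F'$ and $S_{-\delta}F'\to F$ whose two composites are $\tau_{2\delta}$. Then the first induces $P_{z,z'}F\simeq F'$.*

*(b) If $u,u'<0$ on $\{x\}\times\Pi$, there is a natural isomorphism of stalks $(P_{z,z'}F)_x\simeq F_x$.*

*(c) Let $I\subset A$ span $N_{\mathbb R}$. Suppose a path in $\mathcal N$ restricts, on the cone over $I$, to a path of potentials $z_I$ for $I$. Then transport commutes with the inclusions $\mathcal C_{z_I}\subset\mathcal C_z$.*

*Proof.* (a) Apply $L_{z'}$ to $S_{-3\delta}F\to S_{-2\delta}F'\to S_{-\delta}F\to F'$. Both composites of two consecutive arrows become isomorphisms, by the proof of Proposition 6. Hence all three arrows do.

(b) For the skyscraper sheaf $\mathbb C_x$, the functor $\operatorname{Hom}(-,\mathbb C_x)$ is dual to the stalk. By Lemmas 3(a) and 5, it inverts both arrows in $F\leftarrow S_{-\delta}F\to L_{z'}S_{-\delta}F$.

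(c) Take a short step and $F\in\mathcal C_{z_I}$. Lemma 5 for $I$ applies to every $G\in\mathcal C_{z'}$. It shows that $L_{z'_I}S_{-\delta}F$ has the universal property of $L_{z'}S_{-\delta}F$. ∎

## 5. Large radius limits

Let $z=(\xi^\Sigma,\theta)$. At a point of $\mathbb S\times\Pi$ with $g=0$, we have $\sum(z_i-w\xi_i)a_i=0$. This relation is supported on a simplex, so $z_i=w\xi_i$ for all $i$ and $|w|=1$. By Lemma 4, every $F\in\mathcal C_z$ has $w=1$ on $\operatorname{ss}(F)$. Thus $\mathcal C_z$ is exactly the category of sheaves microsupported in
$$\Lambda_{\Sigma,\theta}=\{W=h\}=\bigcup_{\sigma\in\Sigma}\{x:x_i-\theta_i\in\mathbb Z\text{ for }i\in\sigma\}\times\mathbb R_{\ge0}\sigma.$$
For $\theta=0$ this is the skeleton of [FLTZ].

Put $\mathcal X_\Sigma=[X_\Sigma/\mathbb T]$. An object $F\in\operatorname{QCoh}(\mathcal X_\Sigma)$ defines a functor $l\mapsto\operatorname{Hom}(\mathcal O(-l),F)$ on the poset $\mathbb Z^n$. Equivalently, it defines a sheaf for the topology of upward closed sets. Let $\kappa_\theta F$ be its pullback along the continuous map $x\mapsto-\lfloor x-\theta\rfloor$, so that
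$$(\kappa_\theta F)_x=\operatorname{Hom}(\mathcal O(\lfloor x-\theta\rfloor),F).\tag{9}$$
The functor $\kappa_\theta$ is $\mathcal R$-linear and preserves colimits.

For the affine chart $j_\sigma$ of a simplex $\sigma$, it sends $j_{\sigma*}\mathcal O(m)$ to the constant sheaf on the open cone $\{x_i-\theta_i<m_i+1,\ i\in\sigma\}$, extended by zero. By the Čech resolution these objects generate. So $\kappa_\theta$ takes values in $\mathcal C_z$.

We use the **coherent–constructible correspondence** in the following form: *$\kappa_0$ is an equivalence onto the sheaves microsupported in $\Lambda_{\Sigma,0}$.*

After taking $M$-coinvariants, this is Kuwagaki's theorem [Kuw, Theorem 1.3 and §§9, 11]. His functor is glued from the same assignment on charts, up to the antipodal map, a shift and a line bundle twist. The equivariant statement follows, because on both sides every object is a retract of the direct sum of its $M$-translates.

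**Proposition 8.** *Every $\kappa_\theta$ is an equivalence, and transport from $\theta$ to $\theta'$ carries $\kappa_\theta$ to $\kappa_{\theta'}$.*

*Proof.* We have $S_s\kappa_\theta=\kappa_{\theta+s\mathbf 1}$. For $\theta\le\theta'$, (9) gives natural maps $\kappa_\theta\to\kappa_{\theta'}$. They are compatible with composition and equal $\tau_s$ when $\theta'=\theta+s\mathbf 1$. So Lemma 7(a) applies to any nearby $\theta,\theta'$. Since $\kappa_0$ is an equivalence, so is every $\kappa_\theta$. ∎

*Proof of Theorem A(1).* By compactness of $(\mathbb R/\mathbb Z)^n$, the balls of some fixed radius about the potentials $(\xi^\Sigma,\theta)$ are all small. By (L3), $z^c$ lies in the ball about $(\xi^\Sigma,\theta)$ once $\omega$ is far from the boundary of the chamber. Compose $\kappa_\theta$ with transport in this ball, forget equivariance, and take compact objects.

The resulting equivalences are parallel by Proposition 8. Finally, (9) gives $\kappa_{\theta+m}F=\kappa_\theta(F\otimes\mathcal O(m))$, which computes the toric monodromy. ∎

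## 6. Crossing a wall

We prove Theorem A(2). By (L1), the maps $\xi^{e^{-t\omega'},\omega_0}$, $t\in[-\infty,\infty]$, form an arc in $\Xi$. Its ends are the sections $\xi^{\Sigma_\pm}$ of the two phases.

Every linear relation supported on a cell of $\omega_0$ is a multiple of $b$. So a zero of $Az$ along this arc has $z=\zeta b$ for some $\zeta\in\mathbb C^*$. Then $\prod z_i^{b_i}=\prod b_i^{b_i}$, with products over $b_i\neq0$. Comparing arguments gives $\langle\theta,b\rangle\in\eta/2+\mathbb Z$. For our $\theta$, the arc therefore lies in $\mathcal N$.

For $s\gg t_0\gg0$, the path in the theorem deforms to this arc inside $\mathcal N$ by letting $s\to\infty$. Its ends stay in the small balls of §5. Using $\kappa_\theta$ at both ends, transport becomes an $\mathcal R$-linear equivalence
$$\Psi:\operatorname{QCoh}(\mathcal X_+)\to\operatorname{QCoh}(\mathcal X_-).$$
We must show that $\Psi\simeq\Phi_\theta$.

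**Objects.** By homotopy invariance and Proposition 8, $\Psi$ depends on $\theta$ only through $\langle\theta,b\rangle$. Let $m\in\mathsf W_\theta$. The function $\langle-,b\rangle$ maps the cube $(1/4,3/4)^n$ onto $(-\eta/2,\eta/2)$. So, without changing $\langle\theta,b\rangle$, we may arrange
$$-\theta\in m+(1/4,3/4)^n.$$
Then every $e(-\theta_i)$ has negative real part. Hence $u<0$ on $\{0\}\times\Pi$ along the whole arc. Lemma 7(b) and (9) give
$$\operatorname{Hom}(\mathcal O(m),\Psi F)\simeq\operatorname{Hom}(\mathcal O(m),F),$$
naturally in $F$. Therefore $\Psi\mathcal O(m)\simeq\mathcal O(m)$ for every $m\in\mathsf W_\theta$.

**Morphisms.** Let $\mathcal W\subset\operatorname{QCoh}[V/(\mathbb C^*)^n]$ be the cocomplete stable subcategory generated by these line bundles, and let $r_\pm$ be the restrictions to $\mathcal X_\pm$. The category $\mathcal W$ consists of presheaves on the poset $\mathsf W_\theta$. An $\mathcal R$-linear colimit-preserving functor out of it is thus the same as an $(M,\le)$-equivariant functor out of $\mathsf W_\theta$.

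Line bundles have no negative Exts, so their mapping spaces are discrete. We may therefore compare $\Psi r_+$ and $r_-$ as ordinary equivariant functors on $\mathsf W_\theta$.

Choose isomorphisms $\Psi\mathcal O(m)\simeq\mathcal O(m)$. For $m\le m'$, the equivariant maps $\mathcal O(m)\to\mathcal O(m')$ are the multiples of $y^{m'-m}$. So $\Psi$ multiplies this monomial by a nonzero scalar, and these scalars form a cocycle on $\mathsf W_\theta$. This poset is directed, since it is stable under adding $\mathbf 1$. Hence the cocycle is a coboundary, and after rescaling our isomorphisms are natural.

They are also $M$-equivariant. For $l\in M$ with $l\ge0$, the two isomorphisms to be compared differ by a scalar. By naturality and linearity they agree after composition with $y^l$, so the scalar is one. Such $l$ generate $M$. Thus $\Psi r_+\simeq r_-$ on $\mathcal W$, linearly over $\mathcal R$.

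**Conclusion.** The open set $j:V_0\to V$ is a finite union of sets $\{y^m\ne0\}$ with $\langle m,b\rangle=0$. Inverting such monomials preserves $\mathcal W$. By the Čech complex, $j_*$ therefore sends the window category on $V_0$ into $\mathcal W$. Composing $\Psi r_+\simeq r_-$ with $j_*$ gives $\Psi\simeq\Phi_\theta$. This completes the proof of Theorem A. ∎

## 7. Monodromy around the discriminant

To prove Theorem B, we enlarge $A$ so that the meridian becomes conjugate to a single window shift. We then restrict back to $X$.

### 7.1 Two quoted results

For a configuration $I$, we compute $E_I$ in the lattice $N_I$. By [GKZ, Ch. 10, Theorems 1.2 and 1.12′], up to nonzero constants,
$$E_A=\prod_{\Gamma}\Delta_\Gamma^{m_\Gamma},\qquad \lim_{s\to\infty}e^{\lambda s}E_A(e^{-s\omega}c)=\prod_I E_I(c)^{[N:N_I]}.\tag{10}$$
Here $\Gamma$ runs over faces, $I$ runs over the maximal cells of $\omega$, and $\lambda$ is a suitable real number. The polynomial $\Delta_\Gamma$ is the irreducible equation of $\nabla_\Gamma$, or $1$ if $\nabla_\Gamma$ is not a hypersurface.

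The exponent $m_\Gamma$ is the order of the torsion of $N/N_\Gamma$ times the normalized volume under the Newton diagram of the image of $A\setminus\Gamma$ in $(N/N_\Gamma)_{\mathbb R}$. The cells for the heights $(-1,\dots,-1)$ are the faces of that diagram, so the fan of $Z_\Gamma$ triangulates it. Hence
$$m_\Gamma=\sum_\sigma[N:N_\Gamma+N_\sigma],\tag{11}$$
summed over the maximal cones of this fan.

We also use [HLSh, Proposition 3.4]. If $\mathsf W_{\theta'}$ is the window one step below $\mathsf W_\theta$, then $\Phi_{\theta'}^{-1}\Phi_\theta$ is the twist
$$\operatorname{Tw}_F=\operatorname{cone}(FF^R\to\mathrm{id})$$
of a spherical functor $F:D^b(Z)\to D^b(X_+)$. Here $Z$ is the quotient of the subspace fixed by $b$ by the torus $T/b(\mathbb C^*)$, for the stability condition on the wall. Up to a line bundle, $F$ is pullback to $\{y_i=0\text{ whenever }b_i<0\}\subset X_+$ followed by pushforward.

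### 7.2 Enlarging the configuration

Let $k=\operatorname{rank}N_\Gamma$. Since $\Gamma$ is not a vertex, $k\ge2$. Choose a basis $f_1,\dots,f_k$ of $N_\Gamma$ consisting of vectors of height one, and define $f_0$ by
$$f_0+\dots+f_{k-1}=kf_k.$$
After translating by a vector of height zero in $N_\Gamma$, the circuit $B=\{f_0,\dots,f_k\}$ is disjoint from $A$. Its relation is $b=(1,\dots,1,-k)$, and $N_B=N_\Gamma$.

Put $A'=A\sqcup B$. Then $\Gamma'=\Gamma\sqcup B$ is a face of $A'$. It has the same quotient data as $\Gamma$, so $m_{\Gamma'}=m_\Gamma$.

We use two height vectors on $A'$. In each, the nonzero heights are chosen linearly independent over $\mathbb Q$. A relation supported on a cell is orthogonal to the height vector, so it involves only points with $\omega_i=0$.

**First degeneration.** Let $\omega^{(1)}$ vanish on $A$ and be positive on $B$. One maximal cell is $A$. Every other maximal cell is $\Gamma_1\sqcup J$, where $\varnothing\ne J\subset B$ and $\Gamma_1$ is a possibly empty face of $A$. This face does not contain $\Gamma$, because a linear function vanishing on $\Gamma$ vanishes on $B$. All relations on such a cell are supported on $\Gamma_1$.

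Let $\mathbb D_1$ be a small closed holomorphic disc in $(\mathbb C^*)^A$, transverse to $\nabla_\Gamma$ at a generic point. Extend it by constant coefficients on $B$. Distinct faces give distinct components, so $E_I$ has no zero on $\mathbb D_1$ for maximal cells $I\neq A$. The limit of $E_{A'}$ in (10) therefore vanishes only at the centre, to order $m_\Gamma$.

**Second degeneration.** Let $\omega^{(2)}$ vanish on $B$, be positive on $\Gamma$, and lie in the chamber of $Z_\Gamma$ on $A\setminus\Gamma$. The maximal cells containing $B$ are the sets $B\sqcup\sigma$, with $\sigma$ as in (11). All other maximal cells are simplices. So $\omega^{(2)}$ lies in the relative interior of a wall with normal $b$.

The torus defining the stack $Z$ of this wall has cocharacter lattice
$$\ker(\mathbb Z^A\to N/N_B)=\mathbb Z^\Gamma\oplus\ker(\mathbb Z^{A\setminus\Gamma}\to N/N_\Gamma).$$
The first factor acts on $\mathbb C^\Gamma$ with quotient a point. Hence $Z=Z_\Gamma$.

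Each $E_{B\sqcup\sigma}$ is a monomial times $c^b-\prod b_i^{b_i}$, up to a constant. Let $\mathbb D_2$ be a small disc transverse to this hypersurface. By (10) and (11), the limit of $E_{A'}$ again vanishes only at the centre, to order $m_\Gamma$.

**Lemma 9.** *For $j=1,2$ and $s\gg0$, the loop $e^{-s\omega^{(j)}}\partial\mathbb D_j$ is a meridian of $\nabla_{\Gamma'}$.*

*Proof.* By Hurwitz's theorem, $E_{A'}$ has exactly $m_\Gamma$ zeros on the translated disc, counted with multiplicity.

Apply (10) also to $\Gamma'$ and its faces. The limit of $E_{\Gamma'}$ has an isolated zero at the centre, since $\Gamma$ (for $j=1$) or $B$ (for $j=2$) is a maximal cell of $\Gamma'$. For a proper face of $\Gamma'$, the limit has no zero on the disc, since its cells contain neither $\Gamma$ nor $B$. So $\Delta_{\Gamma'}$ vanishes somewhere on the translated disc.

But $\Delta_{\Gamma'}^{m_\Gamma}$ divides $E_{A'}$. Hence this zero is unique and simple, and no other factor vanishes on the disc. ∎

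Since $\nabla_{\Gamma'}$ is irreducible, these two meridians are freely homotopic. Letting $s\to\infty$, the loops $\{z^{c,\omega^{(j)}}:c\in\partial\mathbb D_j\}$ have conjugate monodromies.

The second loop is homotopic to one that crosses the wall just below a singular value of $\langle\theta,b\rangle$ and returns just above it. By §6 and [HLSh], its monodromy is the twist of a spherical functor with source $D^b(Z_\Gamma)$.

This functor factors through a divisor which is a $\mathbb P^{k-1}$-bundle over $Z_\Gamma$, with normal bundle of fibre degree $-k$. The adjunction triangle for this divisor shows that the cone of the unit is $\otimes\,\mathcal L[-k]$, for some line bundle $\mathcal L$ on $Z_\Gamma$.

### 7.3 Restricting to $X$

Base the meridian $\partial\mathbb D_1$ at the large radius limit of $X=X_\Sigma$, and call its monodromy $\mathrm{Mon}$. By (L1), the assignment $z^c\mapsto z^{c,\omega^{(1)}}$ turns this into a loop of potentials for $A'$. That loop is based at the triangulation refining $\omega^{(1)}$ which restricts to $\Sigma$.

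Let $X'$ be this phase and $\mathrm{Mon}'$ the monodromy. By the conjugacy just proved, $\mathrm{Mon}'\simeq\operatorname{Tw}_{F'}$ for a spherical functor $F':D^b(Z_\Gamma)\to D^b(X')$. The cone of its unit is $\otimes\,\mathcal L[-k]$, so the triangle identity gives
$$F'^R\circ\mathrm{Mon}'\simeq\mathcal L\otimes F'^R[1-k].\tag{12}$$

The maximal cells $I$ of $\omega^{(1)}$ give an open cover $j_I:X'_I\to X'$, with $X'_A=X$. By the description of $\kappa_\theta$ on charts, $\kappa_\theta j_{I*}$ takes values in $\mathcal C_{z_I}$. For $I=A$ it is the functor $\kappa_\theta$ of $X$. For $I\ne A$, the restricted loop is contractible, because $z_I$ is nondegenerate over all of $\mathbb D_1$. Lemma 7(c), which is compatible with the action of $M$, gives
$$\mathrm{Mon}'\,j_{A*}\simeq j_{A*}\,\mathrm{Mon},\qquad \mathrm{Mon}'\,j_{I*}\simeq j_{I*}\quad(I\ne A).\tag{13}$$

Let $G$ be a coherent sheaf supported at a closed point of $X'_I$, with $I\ne A$. By (12) and (13),
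$$F'^RG\simeq\mathcal L\otimes F'^RG[1-k].$$
This complex is bounded and $k\ge2$, so $F'^RG=0$. It follows that every object in the image of $F'$ is supported in the closed set $X'\setminus\bigcup_{I\ne A}X'_I$, which is contained in $X$.

Put $F=j_A^*F'$. Both adjoints of $F'$ kill objects supported on $X'\setminus X$. They therefore descend to $D^b(X)$ and are adjoint to $F$. Thus $F$ has the same cotwist as $F'$, and $j_A^*\operatorname{Tw}_{F'}\simeq\operatorname{Tw}_Fj_A^*$. Extending to quasi-coherent sheaves and using (13), we get
$$\mathrm{Mon}\simeq j_A^*\,\mathrm{Mon}'\,j_{A*}\simeq\operatorname{Tw}_F.$$
The twist and cotwist of $F$ are both equivalences, so $F$ is spherical [AL]. All meridians of $\nabla_\Gamma$ are conjugate, and Theorem B follows. ∎

## 8. Compact Calabi–Yau complete intersections

We prove Corollary C. Adjoin to the Cox coordinates of $P$ coordinates $p_j$ of degree $L_j^{-1}$. Since the $L_j$ are nef, $X=\operatorname{Tot}(\bigoplus L_j^{-1})$ is a phase of this Calabi–Yau GIT problem. If $s_j$ are the equations of $Y$, put $f=\sum p_js_j\in R$ and $X_0=\{f=0\}\subset X$. Let $\mathbb G_m$ scale the $p_j$.

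Base change the $\mathcal R$-linear local system to $[\operatorname{Spec}R/\mathbb G_m]$ and to $[\operatorname{Spec}(R/f)/\mathbb G_m]$. By [BFN], the resulting fibres are $\operatorname{QCoh}[X/\mathbb G_m]$ and $\operatorname{QCoh}[X_0/\mathbb G_m]$. Transport commutes with pushforward from the second to the first.

An object on $[X_0/\mathbb G_m]$ is perfect exactly when it is compact. It is bounded coherent exactly when its pushforward to the smooth stack $[X/\mathbb G_m]$ is compact. Monodromy preserves both conditions, so it acts on
$$D^b[X_0/\mathbb G_m]\,\big/\operatorname{Perf}[X_0/\mathbb G_m].$$
By the theorem of Isik, Shipman and Hirano [Is, Sh, Hi], this quotient is equivalent to $D^b(Y)$, compatibly with tensoring by line bundles from $P$.

Choose the splitting of $\mathbb Z^n\to L^\vee$ to be supported on the Cox coordinates of $P$. Then Theorem A(1) gives the stated action of the large radius loops. ∎
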